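# Finite-time breakdown of gravity water waves of large energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the two-dimensional irrotational Euler equations with a free surface, in a tank of length $L$ and mean depth $h$. We prove that every solution whose energy exceeds $Cg\,hL(h+L)$ ceases to be a regular graph solution in finite time. The constant $C$ is absolute, and there is no other condition on the data. We also prove that all standing waves have height at most $C(h+L)$.

## 1. Introduction

Water that is shaken hard enough in a basin does not keep sloshing smoothly. A basic question about the water-wave equations is whether they predict this: does a large value of the conserved energy force a solution to break down? We refer to Craig and Wayne [12] for a general discussion of the problems of long-time existence and wave breaking.

The Cauchy problem is locally well posed (Wu [23], Lannes [17]), and small localized solutions on the line are global (Ionescu and Pusateri [16], Alazard and Delort [3]). Some solutions do break. Castro, Córdoba, Fefferman, Gancedo and López-Fernández [8] constructed graphs that overturn, and self-intersecting surfaces were obtained in [7, 11]. These solutions are found by solving the equations near a prescribed final configuration, so the constructions do not decide the fate of given large data.

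For other equations, breakdown criteria come from virial identities, as in the work of Glassey [14]. For free-surface flows, such identities give growth when gravity is absent or destabilizing (Sideris [21], Alazard and Zuily [5]). Coutand [10] proved finite-time results for two-fluid and fluid–solid problems. The closest result to ours is that of Zhou [24]. He proves blow-up in a tank under a sign condition on a moment of the velocity, assuming in addition that the two contact points stay fixed for all time. This assumption is not part of the water-wave problem, in which the contact points slide along the walls.

We prove that in a tank, large energy alone implies breakdown, within a time determined by the energy. To our knowledge, this is the first such criterion for the full equations.

The question is of interest even for time-periodic solutions. Penney and Price [19] predicted, on deep water, that standing waves have a greatest height. Small standing waves in finite depth were constructed by Plotnikov and Toland [20]. The computations of Wilkening and Yu [22] show that large ones form a fragmented set, including isolated solutions, and do not approach the predicted limiting profile. We know of no earlier a priori bound on their height. We obtain one in every finite depth.

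### Organization of the paper

The results are stated in Section 2. Section 3 contains the exact identities that we use, and Section 4 explains the strategy. The breakdown criterion is proved in Section 5 and the bound on the height in Section 6.

## 2. Main results

### 2.1. The equations

Heights are measured from the bottom. The fluid occupies
$$\Omega(t)=\{(x,y):0\le x\le L,\ 0\le y\le \eta(t,x)\},$$
and its velocity is $u=(u_1,u_2)=\nabla\phi$. The equations are
$$
\begin{aligned}
&\Delta\phi=0,\qquad \phi_t+\tfrac12|\nabla\phi|^2+gy+p=0&&\text{in }\Omega(t),\\
&\eta_t+\eta_x\phi_x=\phi_y,\qquad p=0&&\text{on }y=\eta,\\
&\partial_n\phi=0&&\text{on the bottom and the walls.}
\end{aligned}\tag{2.1}
$$
As usual (see [2]), we identify flows in the tank with even periodic flows.

**Definition 2.1.** A *regular solution* is a solution of (2.1) such that $\eta>0$, and such that $\eta$ and $\phi$ extend to even, $2L$-periodic functions of $x$ which are $C^2$ in all variables up to the boundary.

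Smooth, even, periodic data with $\eta(0,\cdot)>0$ generate a regular solution for a short time [17]. The mean depth and the energy,
$$h=\frac1L\int_0^L\eta\,dx,\qquad E=\iint_{\Omega(t)}\Big(\frac12|u|^2+gy\Big)dy\,dx,$$
are conserved. We measure the energy by the length
$$Y=\frac{E}{ghL}.$$

### 2.2. The breakdown criterion

**Theorem 2.2.** *There is an absolute constant $C$ such that the following holds for all $g,h,L>0$. If a regular solution on $[0,T]$ satisfies*
$$E\ge C\,g\,hL\,(h+L),$$
*then $T\le C\sqrt{Y/g}$.*

**Remark 2.3.** (i) Nothing is assumed about the shape of the data, the size of their derivatives, or the splitting of $E$ into kinetic and potential energy.

(ii) The time $\sqrt{Y/g}$ is, up to a constant, the time of free fall from the height $Y$.

(iii) The theorem does not identify the mechanism: the surface may acquire a vertical tangent, or regularity may be lost in some other way. The proof uses compactness, so $C$ is not explicit. It also uses both the bottom and the walls. We make no claim about infinite depth or non-symmetric periodic waves.

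### 2.3. The height of global solutions

A bound on the energy does not exclude tall thin crests. These are the subject of the second result. Set $\mathcal M(t)=\max_x\eta(t,x)$.

**Theorem 2.4.** *There is an absolute constant $C$ such that, for every regular solution on $[0,\infty)$, either $\mathcal M(t)\le C(h+L)$ for all large $t$, or*
$$\liminf_{t\to\infty}t^{-1}\log\mathcal M(t)>0.$$

We do not know whether the second alternative can occur. It is impossible if $\eta$ is periodic in time, which gives the following.

**Corollary 2.5.** *There is an absolute constant $C$ such that every regular solution with time-periodic surface, whatever its period, satisfies*
$$\max_{t,x}\eta\le C(h+L),\qquad E\le C\,g\,hL\,(h+L).$$

## 3. Exact identities

From now on $g=1$. We remain free to choose the unit of length.

**Notation.** We set
$$k=\tfrac12|u|^2,\qquad e=k+y,\qquad \vartheta=\phi(t,x,y)-\phi(t,x,0),\qquad w(t)=\eta(t,0).$$
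The mean over the fluid and the mean over a vertical column are
$$\langle f\rangle(t)=\frac1{hL}\iint_{\Omega(t)}f\,dy\,dx,\qquad \bar f(t,x)=\frac1\eta\int_0^\eta f\,dy .$$
Thus $\langle \bar f\rangle=\langle f\rangle$ and $\langle e\rangle=Y$. Hardy's inequality in $y$ gives
$$\langle\vartheta^2/y^2\rangle\le4\langle u_2^2\rangle\le 8\langle e\rangle.\tag{3.1}$$

A *particle* is an integral curve $(x(t),y(t))$ of $u$. The flow preserves area, the free surface, the bottom and the walls. We write $\mathbb E$ for the mean over particles with respect to normalized area.

### 3.1. The sign of the pressure

The following is the classical argument for the Taylor sign condition (see [17, 23]).

**Lemma 3.1.** *One has $p\ge0$. Particles on the free surface satisfy*
$$\ddot x=-\alpha\eta_x,\qquad \ddot y=\alpha-1,\qquad\text{with }\alpha\ge0.\tag{3.2}$$

*Proof.* We have $-\Delta p=|\nabla^2\phi|^2\ge0$, and $p_y=-1$ on the bottom. Hence the minimum of $p$ over the periodic domain is attained on the free surface, where $p=0$. There $\alpha=-p_y\ge0$ and $p_x=\alpha\eta_x$. Euler's equation gives (3.2). ∎

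In particular, surface particles satisfy
$$y(t')\ge y(t)+\dot y(t)(t'-t)-\tfrac12(t'-t)^2.\tag{3.3}$$
It also follows that $w(t)+t^2/2$ and $\mathcal M(t)+t^2/2$ are convex.

### 3.2. Multiplier identities

Let $D_t=\partial_t+u\cdot\nabla$. Then
$$D_tu=-\nabla p-(0,1),\qquad D_te=-u\cdot\nabla p,\qquad D_t\phi=k-y-p.\tag{3.4}$$

**Lemma 3.2.** *Let $Z(t,x,y)$ be a Lipschitz vector field tangent to the bottom and to the wetted walls, and let $\Gamma\in C^1(\mathbb R)$. Then, for almost every $t$,*
$$\frac d{dt}\langle Z\cdot u\rangle=\langle u\cdot D_tZ+p\operatorname{div}Z-Z_2\rangle,\tag{3.5}$$
$$\frac d{dt}\langle\Gamma(\phi)e\rangle=\big\langle\Gamma'(\phi)\,(k^2+pk-y^2-py)\big\rangle.\tag{3.6}$$

*Proof.* Use $\frac d{dt}\langle f\rangle=\langle D_tf\rangle$ and (3.4), and integrate $\nabla p$ by parts. There are no boundary terms. In the second case this gives $\langle\Gamma'(\phi)(e(k-y-p)+2pk)\rangle$, which is (3.6). ∎

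If $\langle e\rangle\le1$, the choice $Z=(0,\min(y,\lambda))$ with $\lambda>0$ yields
$$\int_s^t\langle p\,\mathbf 1_{y<\lambda}\rangle\le3\lambda+(t-s)\min(\lambda,1).\tag{3.7}$$

### 3.3. The action inequality

Let $\gamma=(\gamma_1,\gamma_2)$ be an $H^1$ path with $\gamma(t)\in\Omega(t)$. Bernoulli's equation gives
$$\frac d{dt}\phi(t,\gamma)=\tfrac12|\dot\gamma|^2-\gamma_2-\tfrac12|\dot\gamma-u|^2-p.$$
Therefore
$$\big[\phi(\cdot,\gamma)\big]_s^t\le\int_s^t\big(\tfrac12|\dot\gamma|^2-\gamma_2\big).\tag{3.8}$$

Since the surface is a graph, a path stays in the fluid when it is lowered. Let $(x,y)$ be a particle and let $\zeta\in H^1$ satisfy $0\le\zeta\le y$. Apply (3.8) to $(x,y-\zeta)$ and subtract the integral of the last identity in (3.4). The horizontal velocity cancels, and we find
$$\big[\phi(\cdot,x,y-\zeta)-\phi(\cdot,x,y)\big]_s^t\le\int_s^t\big(p+\tfrac12\dot\zeta^2-\dot y\dot\zeta+\zeta\big).\tag{3.9}$$

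We will often use the parabola $\Pi_{s,t}(r)=\frac12(r-s)(t-r)$. It satisfies
$$\max\Pi_{s,t}=\frac{(t-s)^2}8,\qquad\int_s^t\big(\tfrac12\dot\Pi_{s,t}^2-\Pi_{s,t}\big)=-\frac{(t-s)^3}{24}.\tag{3.10}$$

## 4. Strategy of the proof

Taking $Y$ as the unit of length, we must exclude solutions that live for a fixed time in a very narrow and shallow tank.

The first part of the proof uses multipliers. Identities such as (3.5) are weighted forms of the conservation laws of Benjamin and Olver [6]. Weights vanishing at the walls were used for the nonlinear problem in a tank by Alazard [1]; see also [4, 5]. Our weights depend on the solution. One is the cumulative mass, as in interaction Morawetz estimates [9], and it shows that the pressure is small. Others are functions of $\phi$, and they show that the horizontal motion is negligible away from the bottom. In the limit, particles perform vertical parabolic flights.

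The second part uses (3.8), which says that $\phi$ is a subsolution of a Hamilton–Jacobi equation. As in weak KAM theory [13], the limiting particles then minimize the action. By (3.10), the action of two consecutive flights is a strictly concave function of the time of the bounce between them. So a bouncing path cannot be a minimizer if that time can be moved in both directions. This obstruction is related to those of Hopf [15] for geodesics and Mather [18] for billiards. We show that the graph property provides the room needed to move the bounce.

## 5. Proof of Theorem 2.2

The proof has six steps.

**Step 1: the potential on the bottom.** In this step we consider any regular solution on $[0,T]$ with $L\le1$ and $\langle e\rangle\le1$.

**Lemma 5.1.** *There is an absolute constant $C_0$ such that, for all $x,x'\in[0,L]$,*
$$\phi(t,x,0)-\phi(s,x',0)\le\frac{L^2}{2(t-s)}\qquad(0\le s<t\le T),\tag{5.1}$$
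$$\phi(t,x,0)-\phi(s,x',0)\ge-C_0(1+t-s)\qquad(1\le s\le t\le T-1).\tag{5.2}$$

*Proof.* For (5.1), apply (3.8) to uniform motion along the bottom.

For (5.2), set $s'=s-1$, $t'=t+1$, $D=t'-s'\ge2$ and $\lambda=40D$. Consider the following six conditions on a particle: $y\le10$ and $|\vartheta|\le10y$ at each of the times $s'$ and $t'$, and
$$\int_{s'}^{t'}(y+|\dot y|)\le30D,\qquad\int_{s'}^{t'}p\,\mathbf 1_{y<\lambda}\le10(3\lambda+D).$$
By (3.1), (3.7) and Markov's inequality, each condition fails for at most one tenth of the particles. So some particle satisfies all six.

This particle stays below the height $\lambda$. By (3.4),
$$\phi(t',x(t'),0)-\phi(s',x(s'),0)\ge-200-1240D.$$
We conclude by applying (5.1) on $[s',s]$ and on $[t,t']$. ∎

Fix an absolute constant $\tau_0\ge1$ such that $\tau_0^3/24\ge C_0(1+\tau_0)+\frac12$.

**Lemma 5.2.** *Let $I\subset[1,T-1]$ be an interval of length $\tau_0$. If $\xi\in H^1(I;[0,L])$ and $\eta(t,\xi(t))\ge\tau_0^2/8$ on $I$, then $\int_I\dot\xi^2\ge1$. Moreover,*
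$$w<\tau_0^2\quad\text{on }[1+\tau_0,\,T-1-\tau_0].\tag{5.3}$$

*Proof.* Write $I=[s,t]$. Apply (3.8) to the path $(\xi,\Pi_{s,t})$, and use (3.10) and (5.2). This proves the first claim.

If $w(t)\ge\tau_0^2$, then (3.3) gives $w\ge\tau_0^2/2$ on $[t-\tau_0,t]$ or on $[t,t+\tau_0]$. The path $\xi=0$ then contradicts the first claim. ∎

**Step 2: uniform estimates.** Suppose that Theorem 2.2 is false. After rescaling, we obtain a sequence of regular solutions on $[0,T]$ with
$$T=50\tau_0,\qquad\langle e\rangle=1,\qquad h_n+L_n\to0.$$
We often omit the index $n$. We take $n$ large and pass to subsequences freely. Constants $C$ do not depend on $n$. Set
$$J=[4\tau_0,46\tau_0],\qquad R=8\tau_0^2,$$
and normalize $\phi$ by $\phi(1,0,0)=0$.

**Lemma 5.3.** *The following estimates hold:*
$$\int_0^T\langle p\rangle\le C\sqrt h,\qquad\int_0^T\langle\eta p\rangle\le Ch,\tag{5.4}$$
$$\max_{[0,T]}\langle y^2\rangle\le C,\qquad\sup_J\,\langle y^2\mathbf 1_{y\ge R}\rangle\le CL^2,\tag{5.5}$$
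$$\int_0^T\Big\langle\frac{k^2}{1+\phi^2}\Big\rangle\le C.\tag{5.6}$$

*Proof of (5.4).* Take $Z=(m,0)$ with $m=x-h^{-1}\int_0^x\eta$. This function vanishes on both walls, and
$$|m|\le L,\qquad m_x=1-\eta/h,\qquad m_t=\eta\,\overline{u_1}/h.$$
Hence (3.5) reads
$$\frac d{dt}\langle mu_1\rangle=\langle u_1^2+p\rangle-\frac1h\big\langle\eta\,\big((u_1-\overline{u_1})^2+p\big)\big\rangle.$$
It follows that $\int_0^T\langle\eta p\rangle\le h\big(C+\int_0^T\langle p\rangle\big)$. On the other hand, (3.7) with $\lambda=\sqrt h$ gives
$$\int_0^T\langle p\rangle\le C\sqrt h+h^{-1/2}\int_0^T\langle\eta p\rangle.$$
These two inequalities imply (5.4) when $h\le1/4$.

*Proof of (5.5).* Let $N=\max_{[0,T]}\langle y^2\rangle$ and $\rho=(y-\tau_0^2)_+$. Let $\chi(t)$ be a cut-off function supported in $[2\tau_0,48\tau_0]$ and equal to $1$ on $J'=[3\tau_0,47\tau_0]$.

By (5.3), the field $Z=(\chi^2\rho^2(x-L),0)$ vanishes on the wetted part of both walls. So (3.5) gives
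$$\int_0^T\chi^2\langle\rho^2(u_1^2+p)\rangle\le2L\int_0^T\big\langle\chi\rho|u_1|\,(|\chi'|\rho+\chi|u_2|)\big\rangle.$$
By Young's inequality,
$$\int_{J'}\langle\rho^2(u_1^2+p)\rangle\le CL^2(1+N).\tag{5.7}$$

We claim that any particle with $z:=y(t)\ge R$ at a time $t\in J$ satisfies
$$z^2\le16\int_{J'}\rho^2(\dot x^2+p).\tag{5.8}$$
Note that $\rho\ge z/4$ wherever $y\ge z/2$. If $y\ge z/2$ on $[t-\tau_0,t]$ or on $[t,t+\tau_0]$, then (5.8) follows from Lemma 5.2.

Otherwise there are $s_1<t<s_2$ with $s_2-s_1\le2\tau_0$, such that $\zeta=y-z/2$ is positive on $(s_1,s_2)$ and vanishes at the endpoints. Its maximum $\mu$ is at least $4\tau_0^2$. By (3.9),
$$\int_{s_1}^{s_2}p\ge\int_{s_1}^{s_2}\big(\tfrac12\dot\zeta^2-\zeta\big)\ge\frac{\mu^2}{\tau_0}-2\tau_0\mu\ge1.$$
This proves (5.8).

Averaging (5.8) over the particles and using (5.7), we get $\langle y^2\mathbf 1_{y\ge R}\rangle\le CL^2(1+N)$ on $J$. The function $\langle y^2\rangle^{1/2}$ is $\sqrt2$-Lipschitz in time, so $N\le C+CL^2(1+N)$. This gives (5.5) for small $L$.

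*Proof of (5.6).* By (3.6) with $\Gamma=\arctan$, the integral is at most $\pi+\int_0^T\langle y^2+\eta p\rangle$. ∎

By Lemma 5.1, $\phi_n(t,x,0)$ is uniformly bounded for $2\le t\le T-1$. We may assume that $\phi_n(t,0,0)$ converges at every rational time in this interval. By (5.1), there is then a nonincreasing function $\Phi$ on $(2,T-1)$ such that
$$\phi_n(t,\cdot,0)\to\Phi(t)\quad\text{uniformly in }x,\text{ at every continuity point }t\text{ of }\Phi.\tag{5.9}$$
By (5.3) and convexity, we may also assume that $w_n\to w_\infty$ uniformly on $J$.

**Step 3: the horizontal velocity.** We record the values of the potential on the left wall in the set
$$\mathcal W_n=\{(t,y,\phi_n(t,0,y)):0\le t\le T,\ 0\le y\le w_n(t)\}\subset\mathbb R^3.$$
We may assume that $\min(1,\operatorname{dist}(\cdot,\mathcal W_n))$ converges locally uniformly to a Lipschitz function $d$. Set
$$\mathcal W=\{d=0\},\qquad q(t,y,f)=\frac{d(t,y,f)}{1+y^2+f^2}.$$
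Every point of $\mathcal W$ is a limit of points of $\mathcal W_n$.

**Lemma 5.4.** *One has $\int_J\langle q(t,y,\phi)\,u_1^2\rangle\to0$.*

*Proof.* Fix $\varepsilon>0$ and set $G(t,y,f)=\chi(t)(q-\varepsilon)_+$. This function is Lipschitz and compactly supported, and $d\ge\varepsilon$ on its support. Hence it vanishes on $\mathcal W_n$ for large $n$.

We can therefore use $Z=((x-L)G(t,y,\phi),0)$ in (3.5). The two terms containing $p\,u_1G_f$ cancel, and we obtain
$$\int_0^T\langle G\,(u_1^2+p)\rangle=\int_0^T\big\langle(L-x)\,u_1\,\big(G_t+G_yu_2+G_f\,(k-y)\big)\big\rangle.$$
On the support of $G$, both $y$ and $\phi$ are bounded. By (5.6), the right-hand side is at most $C_\varepsilon L$. Since $q\le G+\varepsilon$ for $t\in J$, the upper limit of the quantity in the lemma is at most $2\varepsilon|J|$. ∎

**Step 4: limit trajectories.** For a particle and $\zeta\in H_0^1(J)$, set
$$\Lambda(\zeta)=\int_J(\zeta-\dot y\dot\zeta)=\int_J\zeta\,(\ddot y+1).$$
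If $0\le\zeta\le y$ and $0<\varepsilon\le1$, then (3.9) applied to $\varepsilon\zeta$ gives
$$\Lambda(\zeta)\ge-\frac1\varepsilon\int_Jp-\frac\varepsilon2\int_J\dot\zeta^2.\tag{5.10}$$

Fix $\omega\in C^1(J)$, vanishing at the endpoints, with $0<\omega\le1$ in the interior. Then
$$\mathbb E\,\Lambda(\omega y)=-\int_J\omega\langle yp_y\rangle=\int_J\omega\langle p\rangle\to0.$$
By (5.10) with $\varepsilon=h^{1/4}$ and Lemma 5.3, the mean of the negative part of $\Lambda(\omega y)$ also tends to zero. Hence $\mathbb E|\Lambda(\omega y)|\to0$. Together with Lemmas 5.3 and 5.4, this shows that
$$\sigma=\int_J\big(p+q(t,y,\phi)\,\dot x^2+(y-R)_+\big)+|\Lambda(\omega y)|$$
satisfies $\delta_n:=\mathbb E\sigma+1/n\to0$.

Define the *cost* of a particle by
$$c=\frac\sigma{\delta_n}+\int_J\Big(y^2+k+\frac{k^2}{1+\phi^2}+\frac{\vartheta^2}{y^2}+\frac{y^{1/2}}{|y-w|^{1/2}}\Big).$$
The last term of the integrand has column mean at most $2\sqrt2$. Therefore
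$$\mathbb E\,c\le C.\tag{5.11}$$
We also regard $c$ as a function of $(t,x,y)$, constant along particles.

Consider particles $(x_n,y_n)$, one for each solution in some subsequence, with bounded cost. A weak limit $y$ of $y_n$ in $H^1(J)$ is called a *limit trajectory*. The convergence is then uniform, and $0\le y\le R$. A *flight* of $y$ is an interval $[s,t]$ in the interior of $J$ such that $y(s)=y(t)=0$ and $y>0$ on $(s,t)$.

**Lemma 5.5.** *Let $y$ be a limit trajectory.*

(a) *One has $\ddot y=-1$ on $\{y>0\}$. In particular, the components of this set have length at most $\sqrt{8R}=8\tau_0$.*

(b) *If $s<t$ are zeros of $y$ in the interior of $J$, then*
$$\Phi(t)-\Phi(s)\ge\int_s^t\big(\tfrac12\dot y^2-y\big).$$

(c) *If $[s,t]$ is contained in a flight, then*
$$\Phi(t)-\Phi(s)\le-\frac{(t-s)^3}{24}.$$
*Equality holds if $[s,t]$ is a flight.*

*Proof.* (a) Let $\zeta$ be a test function supported in $\{y>0\}$, scaled so that $|\zeta|\le\omega y/2$. For large $n$, (5.10) applies to $(\omega y_n\pm\zeta)/2$. Letting $n\to\infty$ and then $\varepsilon\to0$, we get
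$$\liminf\Lambda_n(\omega y_n\pm\zeta)\ge0.$$
Since $\Lambda_n(\omega y_n)\to0$, it follows that $\Lambda_n(\zeta)\to0$. This is (a).

(b) Let $f_n(t)=\phi_n(t,x_n(t),y_n(t))$. By (3.4), $\dot f_n$ is bounded in $L^1(J)$. The bound on the cost shows that $\vartheta_n=f_n-\phi_n(t,x_n,0)$ is bounded in $L^2(J)$. Hence $f_n$ is uniformly bounded, and so $k_n$ is bounded in $L^2(J)$.

Since $\int_Jp\to0$, we may assume that $f_n\to f$ uniformly, with $f\in H^1(J)$, and that $\dot x_n^2/2\rightharpoonup\kappa\ge0$ in $L^2(J)$. By weak lower semicontinuity,
$$\dot f\ge\kappa+\tfrac12\dot y^2-y.\tag{5.12}$$
We may also assume that $\vartheta_n/y_n\rightharpoonup\nu$ in $L^2(J)$. By (5.9), $f-\Phi=\nu y$ almost everywhere.

Let $\tau$ be an interior zero of $y$. Then $y(t)^2\le C|t-\tau|$, so $(f-\Phi)^2/|t-\tau|$ is integrable. This forces $\Phi(\tau-)=f(\tau)=\Phi(\tau+)$. Now (b) follows from (5.12).

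(c) We first prove that $\kappa=0$ almost everywhere on $\{y>0\}$.

The bound on the cost gives $\int_Jq(t,y,f)\,\kappa=0$. So $\kappa$ vanishes almost everywhere outside
$$S=\{t:(t,y(t),f(t))\in\mathcal W\}.$$
At interior times of $J$ belonging to $S$ we have $y\le w_\infty$. By Fatou's lemma, applied to the last term of the cost, $y\ne w_\infty$ almost everywhere on $\{y>0\}$. Thus almost every $t\in S\cap\{y>0\}$ has the following properties: $y(t)<w_\infty(t)$, both $y$ and $f$ are differentiable at $t$, and $t$ is a limit of points $t'\in S$ with $t'>t$.

For such $t'$ close to $t$, approximate the two corresponding points of $\mathcal W$ by points of $\mathcal W_n$. For large $n$, uniform motion along the left wall between these two points stays below $w_n$. Applying (3.8) and passing to the limit, we get
$$f(t')-f(t)\le\frac{(y(t')-y(t))^2}{2(t'-t)}-(t'-t)\frac{y(t)+y(t')}2.$$
Hence $\dot f(t)\le\frac12\dot y(t)^2-y(t)$. Comparison with (5.12) proves that $\kappa=0$ almost everywhere on $\{y>0\}$.

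Now let $s<t$ be continuity points of $\Phi$ in the interior of a flight. On $[s,t]$, the function $y-\Pi_{s,t}$ is affine and positive. So the path $(x_n,\Pi_{s,t})$ lies in the fluid for large $n$. Since $\int_s^t\dot x_n^2\to0$, the inequality in (c) follows from (3.8), (3.10) and (5.9).

It extends to all subintervals of the flight, by approximation from inside and monotonicity of $\Phi$. For the whole flight, the reverse inequality follows from (a) and (b). ∎

**Step 5: the flights in a column are nested.** Fix $t_*\in[16\tau_0,35\tau_0]$. A *good column* at time $t_*$ is a sequence of abscissas $\xi_n$, along some subsequence, such that
$$\overline{c+e}\,(t_*,\xi_n)\ \text{is bounded},\qquad\eta_n(t_*,\xi_n)\to H>0.$$
The first condition bounds $\eta_n(t_*,\xi_n)$. It also bounds $\vartheta_n(t_*,\xi_n,\cdot)$ in $H^1$. We always pass to a subsequence along which the latter converges, locally uniformly on $[0,H)$, to a function $F\in H^1(0,H)$.

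A *trajectory of the column at height $z\in(0,H)$* is a limit trajectory with $y(t_*)=z$, obtained from particles with $x_n(t_*)=\xi_n$. By Fatou's lemma, $\liminf c_n(t_*,\xi_n,z)<\infty$ for almost every $z$. So such trajectories exist at almost every height. They may come from different subsequences, but $F$ and $\Phi$ are common to all of them.

**Lemma 5.6.** *There are positive, nondecreasing, locally Lipschitz functions $a,b$ on $(0,H)$, with $a(z)b(z)=2z$, such that every trajectory of the column at height $z$ has the flight $[t_*-a(z),\,t_*+b(z)]$.*

*Proof.* Consider a trajectory at height $z$ and set $v=\dot y(t_*)$. By Lemma 5.5(a), $t_*$ lies in a flight $[t_*-a,t_*+b]$, where
$$a=\sqrt{v^2+2z}-v,\qquad b=\sqrt{v^2+2z}+v,\qquad a+b\le8\tau_0.\tag{5.13}$$

Let $0<\delta<z$ and $s\in(t_*-a,t_*)$. Let $\zeta$ be affine, with $\zeta(s)=0$ and $\zeta(t_*)=\delta$. By concavity, $y-\zeta>0$ on $[s,t_*]$, so (3.9) applies for large $n$. In the limit it gives
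$$F(z-\delta)-F(z)\le-v\delta+\frac{\delta^2}{2(t_*-s)}.$$
Let $s\to t_*-a$, and argue in the same way after the time $t_*$. We obtain
$$-\frac{\delta^2}{2b}\le F(z-\delta)-F(z)+v\delta\le\frac{\delta^2}{2a}.\tag{5.14}$$
In particular, $v=v(z)$ is the left derivative of $F$ at $z$, so it depends only on $z$.

Fix $z_0>0$. For $z\ge z_0$, both $1/(2a)$ and $1/(2b)$ are at most $K=2\tau_0/z_0$. Let $z'<z$ be heights of trajectories with $z'\ge z_0$ and $\delta=z-z'<z_0$. Apply (5.14) at $z$ with the increments $\delta$ and $2\delta$, and at $z'$ with the increment $\delta$. Eliminating $F$, we find
$$|v(z)-v(z')|\le6K\delta.$$
So $v$ extends to a locally Lipschitz function on $(0,H)$.

Define $a$ and $b$ everywhere by the formulas in (5.13). Then (5.14) holds for all $z$ by continuity, and $F'=v$. Letting $\delta\to0$ gives $-1/b\le v'\le1/a$ almost everywhere. Differentiating $ab=2z$ and $b-a=2v$, we conclude that
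$$(a+b)\,a'=2(1-av')\ge0,\qquad(a+b)\,b'=2(1+bv')\ge0.\qquad∎$$

**Step 6: the contradiction.** We first check that some mass is in flight: there is $t_1\in[25\tau_0,26\tau_0]$ such that $\langle y\rangle(t_1)$ does not tend to zero.

Suppose otherwise. By (5.5) and (3.1), both $\langle y^2\rangle$ and $\langle\vartheta\rangle$ tend to zero at every time of this interval. Then (5.1) gives
$$\langle\phi\rangle(26\tau_0)-\langle\phi\rangle(25\tau_0)\le o(1).$$
But by (3.4), the left-hand side equals $\int_{25\tau_0}^{26\tau_0}(1-2\langle y\rangle-\langle p\rangle)$, which tends to $\tau_0$. This is impossible.

Since $\langle y^2\rangle$ is bounded, there is therefore $c_0>0$ such that $\langle\mathbf 1_{\eta\ge c_0}\rangle(t_1)\ge c_0$ along a subsequence.

We will need to follow a particle into a second column. For this purpose, set
$$c^\sharp=c+\int_J\Big(\overline{c+e}\,(t,x(t))+\Big(1-\frac{y(t)}{\eta(t,x(t))}\Big)^{-1/2}\Big)dt.$$
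By (5.11), $\mathbb E\,c^\sharp\le C$. By Markov's inequality, we can choose a good column $\xi_n$ at time $t_1$ on which the column mean of $c^\sharp$ is also bounded. By Fatou's lemma, at almost every height this column has a trajectory obtained from particles with bounded $c^\sharp$.

Let $a,b$ be given by Lemma 5.6. Since $ab=2z$, they are not both constant. We assume that $b$ is not constant. The other case is the same argument read backward in time.

Let $\mathcal N$ be the set of $\tau$ such that $t\mapsto\Phi(t)+(t-\tau)^3/24$ is constant on some open interval. An interval with rational endpoints determines at most one such $\tau$, so $\mathcal N$ is countable.

The range of $b$ is a nontrivial interval, and $b$ maps null sets to null sets. We can therefore choose a trajectory $y$ of the column, at a height $z$, obtained from particles $(x_n,y_n)$ with bounded $c^\sharp$, such that
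$$b(z)<\sup b,\qquad\tau:=t_1+b(z)\notin\mathcal N.$$
Let $[s,\tau]$ be its flight through $t_1$, and set $\ell=\tau-s$.

*There is room after the landing.* By Lemma 5.6, some higher trajectory has a flight that contains $[s,\tau]$ and ends strictly later. By Lemma 5.5(c),
$$\Phi(\tau+\varepsilon)-\Phi(s)\le-\frac{(\ell+\varepsilon)^3}{24}\quad\text{for small }|\varepsilon|,\tag{5.15}$$
with equality at $\varepsilon=0$.

*The particle takes off again at once.* By (5.15), $\Phi(\tau+\varepsilon)-\Phi(\tau)\le-\ell^2\varepsilon/8$ for small $\varepsilon>0$. If $y(\tau+\varepsilon)=0$, then Lemma 5.5(b) bounds the same difference from below by $-\varepsilon\max_{[\tau,\tau+\varepsilon]}y$. Since $y(\tau)=0$, this is impossible for small $\varepsilon$. So $y$ has a second flight $[\tau,\tau']$. Set $\ell'=\tau'-\tau$.

*There is room before the take-off.* By Fatou's lemma, there are a time $t_2\in(\tau,\tau')$ with $t_2\le\tau+\tau_0$, and a subsequence, along which the integrand in $c^\sharp$ is bounded at $t_2$. After a further extraction, $x_n(t_2)$ is a good column at time $t_2$. Its height $H_2$ satisfies $H_2>z_2:=y(t_2)$, and $y$ is one of its trajectories. Let $a_2,b_2$ be the corresponding functions, so that $t_2-a_2(z_2)=\tau$.

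Suppose that $a_2$ is constant on $[z_2,H_2)$. Then, for almost every $z'$ in this interval, $[\tau,\,t_2+2z'/a_2(z_2)]$ is a flight of some limit trajectory. By Lemma 5.5(c),
$$\Phi(t)+\frac{(t-\tau)^3}{24}=\Phi(\tau)$$
for almost every $t$ in an open interval. By monotonicity of $\Phi$, this holds on the whole interval, which contradicts $\tau\notin\mathcal N$.

Hence some higher trajectory of the second column has a flight that contains $[\tau,\tau']$ and starts strictly earlier. It follows that
$$\Phi(\tau')-\Phi(\tau+\varepsilon)\le-\frac{(\ell'-\varepsilon)^3}{24}\quad\text{for small }|\varepsilon|,\tag{5.16}$$
with equality at $\varepsilon=0$.

Adding (5.15) and (5.16), we obtain
$$(\ell+\varepsilon)^3+(\ell'-\varepsilon)^3\le\ell^3+\ell'^3\quad\text{for all small }|\varepsilon|.$$
The left-hand side is strictly convex in $\varepsilon$, so it cannot have a local maximum at $0$. This contradiction proves Theorem 2.2. ∎

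## 6. Proof of Theorem 2.4

Consider a regular solution on $[0,\infty)$. By Theorem 2.2, $Y\le C(h+L)$. Take $C_1(h+L)$ as the unit of length, where $C_1$ is a large absolute constant. Then $\langle e\rangle\le1$ and $L\le1/C_1$, so Lemma 5.2 applies. Set
$$\tau_1=\tau_0+2,\qquad R_1=4\tau_1^2.$$

**Lemma 6.1.** *If $C_1$ is large enough, then for every $t_0\ge\tau_1$ with $\mathcal M(t_0)\ge R_1$,*
$$\max\{\mathcal M(t_0-\tau_1),\,\mathcal M(t_0+\tau_1)\}\ge2\mathcal M(t_0).$$

*Proof.* Suppose not, and set $A=\mathcal M(t_0)$. We construct a slow path under the crest, which will contradict Lemma 5.2.

By convexity, $\mathcal M\le2A+\tau_1^2/2\le3A$ on $[t_0-\tau_1,t_0+\tau_1]$. By (3.3), all surface particles then satisfy
$$|\dot y|\le4A\quad\text{for }|t-t_0|\le\tau_0+1.$$
Let $P$ be a surface particle of height $A$ at time $t_0$. By (3.3), $y_P\ge7A/8$ on an interval $I$ of length $\tau_0$ having $t_0$ as an endpoint.

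Divide $I$ into equal subintervals of length $\delta\in[1/200,1/100]$. Let $[s,s+\delta]$ be one of them, and set $I'=[s-\delta,s+2\delta]$. On $I'$, the height of each surface particle differs by at most $A/8$ from its value at time $s$.

Let $\mathcal A$ be the maximal arc of surface particles that contains $P$ and on which $y(s)\ge A/4$. On $I'$, we have $y_P\ge3A/4$, and $y\ge A/8$ on $\mathcal A$. Each endpoint of $\mathcal A$ either lies on a wall or has height at most $3A/8$.

Set $B(y)=L(3-4y/A)_+^3$ and
$$r(t)=\max_{\mathcal A}\big(x-B(y)\big),\qquad l(t)=\min_{\mathcal A}\big(x+B(y)\big).$$
Since $B(y_P)=0$, we have $l\le x_P\le r$. The interval $[l,r]$ lies in the horizontal projection of $\mathcal A$, so $\eta\ge A/8$ on it.

We have $B(y)>L$ for $y\le3A/8$. So a particle realizing the maximum $r(t)$ is either on a wall, where $\eta_x=0$, or interior to $\mathcal A$, where $B'(y)\eta_x=1$. Since $B'\le0$, in both cases $\eta_x+B'\le0$. By (3.2), this particle satisfies, at that time,
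$$\frac{d^2}{dt^2}\big(x-B(y)\big)=-\alpha(\eta_x+B')+B'-B''\dot y^2\ge-CL.$$
Here $C$ is absolute, because $|B'|\le108L/A$ and $0\le B''\le288L/A^2$.

Thus, at each time, $r$ is touched from below by a $C^2$ function with second derivative at least $-CL$. It follows that $r+CL(t-s)^2/2$ is convex on $I'$. As $0\le r\le L$, this gives $|\dot r|\le C'L$ on $[s,s+\delta]$, with $C'$ absolute. By symmetry, the same bound holds for $l$.

On $[s,s+\delta]$, define $\xi=l+\theta\,(r-l)$, where $\theta(t)\in[0,1]$ is affine and is chosen so that $\xi=x_P$ at both endpoints. These pieces join into a Lipschitz path on $I$, with
$$\eta(t,\xi(t))\ge A/8\ge\tau_0^2/8,\qquad|\dot\xi|\le C''L.$$
This contradicts Lemma 5.2 when $C_1$ is large. ∎

We can now conclude. Suppose first that, for some $t_0\ge\tau_1$,
$$\mathcal M(t_0)\ge R_1\quad\text{and}\quad\mathcal M(t_0+\tau_1)\ge2\mathcal M(t_0).$$
Set $t_j=t_0+j\tau_1$. Lemma 6.1 and induction give $\mathcal M(t_{j+1})\ge2\mathcal M(t_j)$ for all $j\ge0$. Since $\mathcal M+t^2/2$ is convex, we have $\mathcal M\ge\mathcal M(t_j)-\tau_1^2$ on $[t_j,t_{j+1}]$ for $j\ge1$. So $\mathcal M$ grows at least exponentially.

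If there is no such $t_0$, then Lemma 6.1 gives
$$\mathcal M(t)\le\max\{R_1,\ \tfrac12\mathcal M(t-\tau_1)\}\quad\text{for all }t\ge\tau_1.$$
Hence $\mathcal M(t)\le R_1$ for all large $t$. In the original units, this reads $\mathcal M(t)\le R_1C_1(h+L)$. ∎
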